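\documentclass[11pt,letterpaper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{microtype}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem*{bhconj}{Boone--Higman conjecture}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\setlist[enumerate,1]{label=\textup{(\roman*)}}

\newcommand{\newword}[1]{\textbf{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\Search}{\mathcal{S}}
\newcommand{\fin}{\mathrm{fin}}
\DeclareMathOperator{\ind}{ind}

\begin{document}

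\title[Boone--Higman embeddings preserving dimension]{Boone--Higman embeddings that preserve dimension and torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every finitely generated group $H$ with solvable word problem embeds as a malnormal, undistorted subgroup of a finitely presented simple group $G$ in which every element of finite order is conjugate into $H$. Moreover, $G$ has a classifying space with finite $2$-skeleton and with no more cells in higher dimensions than $H$ needs. In particular, every torsion-free hyperbolic group embeds in a simple group with a finite classifying space, and there are simple groups with finite classifying spaces in every cohomological dimension $n\ge 2$. The proof combines a new aspherical Higman embedding with small cancellation and the recursion theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

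In the early 1970s, Boone and Higman proposed that solvability of the word problem can be read off from the overgroups of a group \cite{BH}.

\begin{bhconj}
Among finitely generated groups, those with solvable word problem are exactly the subgroups of finitely presented simple groups.
\end{bhconj}

It is elementary that such subgroups have solvable word problem. For fifty years the converse was attacked one class of groups at a time; see the survey \cite{survey}. Belk, Bleak, Matucci and Zaremsky proved it for hyperbolic groups \cite{BBMZ}, and Belk, Fournier-Facio, Hyde and Zaremsky proved it for $\mathrm{Aut}(F_n)$ \cite{BFHZ}. In September 2026, two preprints of OpenAI established the whole conjecture \cite{OAI1} and showed that the simple group can be taken to have type $\F_\infty$ \cite{OAI2}.

In each of these results the simple group is a twisted Brin--Thompson group. It therefore contains Thompson's group $V$ and every finite group, and it has infinite cohomological dimension, even when the group being embedded is free. The purpose of this paper is to show that a Boone--Higman embedding need not create any torsion or any cells above dimension two. Our simple groups are not Thompson-like, and the proofs are independent of the results just quoted.

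\subsection{Statement of results and background}\label{ssec:statement}

A group has \newword{type $\F_n$} if it has a classifying space with finite $n$-skeleton, \newword{type $\F_\infty$} if this holds for all $n$, and \newword{type $\F$} if it has a finite classifying space. A subgroup $H\le G$ is \newword{malnormal} if $H\cap gHg^{-1}=\{1\}$ for all $g\notin H$, and \newword{undistorted} if the inclusion is a quasi-isometric embedding. For hyperbolic groups we obtain the following strengthening of \cite[Theorem~A]{BBMZ}.

\begin{maintheorem}\label{thrm:hyp}
Every hyperbolic group $H$ is a malnormal, undistorted subgroup of a simple group $G$ of type $\F_\infty$ in which every element of finite order is conjugate into $H$. If $H$ is torsion-free, then $G$ can be taken to have type~$\F$.
\end{maintheorem}

Hyperbolicity turns out to play no role. Our main result applies to every group that can have a Boone--Higman embedding at all.

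\begin{maintheorem}\label{thrm:main}
Let $H$ be a finitely generated group with solvable word problem. Let $K_H$ be any classifying space for $H$ whose $2$-skeleton is the complex of a computably enumerable presentation with finitely many generators. Then $H$ embeds in an infinite, $2$-generated, finitely presented simple group $G$ with the following properties.
\begin{enumerate}
\item $G$ has a classifying space with finite $2$-skeleton that has the same number of $n$-cells as $K_H$ for every $n\ge 3$.
\item Every element of finite order in $G$ is conjugate into $H$.
\item $H$ is malnormal and undistorted in $G$.
\item For all $g,w\in G$ with $w\ne 1$, the element $g$ is a product of five conjugates of $w$.
\end{enumerate}
\end{maintheorem}

Such a space $K_H$ always exists. Part (ii) is best possible, and so is the dimension $\max(2,\dim K_H)$ in part (i) when $K_H$ has least possible dimension, since $G$ contains $H$ and is not free. In particular, the Boone--Higman conjecture holds inside several smaller classes of groups.

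\begin{maincorollary}\label{cor:classes}
Let $H$ be a finitely generated group with solvable word problem.
\begin{enumerate}
\item If $H$ is torsion-free, it embeds in a torsion-free finitely presented simple group.
\item If $H$ has type $\F$, it embeds in a simple group of type $\F$.
\item If $H$ has a computably enumerable aspherical presentation on finitely many generators, it embeds in a simple group with a finite aspherical presentation.
\end{enumerate}
\end{maincorollary}

Part (iii) should be compared with Sapir's theorem \cite{Sapir}, which provides an overgroup with a finite aspherical presentation, with no assumption on the word problem and no claim of simplicity. Similarly, Wagner \cite{Wagner} has constructed malnormal, undistorted embeddings into finitely presented groups that need not be simple.

The simple groups of Burger and Mozes \cite{BM} have cohomological dimension~$2$. Fournier-Facio and Sun \cite{FS} constructed finitely generated simple groups of every dimension $n\ge 2$, as limits of small cancellation quotients. Amir and Lazarovich note that all known finitely presented simple groups have cohomological dimension $2$ or $\infty$, and ask whether other values occur \cite[Question~7.1]{AL}. Taking $H=\Z^n$ answers this.

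\begin{maincorollary}\label{cor:dim}
For every $n\ge 2$ there is a simple group of type $\F$ and cohomological dimension $n$.
\end{maincorollary}

\subsection{Outline of the proof}\label{ssec:outline}

We build three groups $Q\le\Pi\twoheadrightarrow G$.

The group $Q=\langle x_1,x_2\rangle$ is an infinitely presented small cancellation group containing $H$. For each word $w$ approved by a certain Turing machine, its relators express every element as a product of five conjugates of $w$. Relators of this shape, and the idea of controlling them by a count over the whole diagram, come from Muranov's boundedly simple groups \cite{Muranov}.

The group $\Pi$ is a finitely presented overgroup of $Q$. To construct it we subdivide each relator of $Q$ into a large ``hemisphere'' of bounded geometry, color the edges with finitely many colors, and let a separate free group enumerate the faces of each color type. The instructions for gluing the faces together are encoded by HNN extensions in the manner of Aanderaa and Cohen \cite{AC}. The coloring was suggested by the use of colored planar graphs in multiparty computation over groups \cite{DPSW}. This embedding preserves asphericity. Its key feature is that a planar surface in $\Pi$ with $d$ sides cuts down to a surface in $Q$ with at most $10^4d$ sides, \emph{whatever the relators of $Q$ are} (Proposition~\ref{prop:extract}).

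The group $G$ is obtained from $\Pi$ by setting each new generator equal to a long word in $x_1$ and $x_2$, so that it is a finitely presented quotient of $Q$. This step is an idea of Rips, recorded in \cite[Section~1]{Sapir}, where the difficulty is noted of proving that the quotient does not collapse. The uniform bound above is what overcomes it.

Finally, $G$ will be simple if the machine approves exactly the words that are nontrivial in $G$. This is circular, since $G$ depends on the machine, and we close the circle with Kleene's recursion theorem. The recursion theorem is used for a similar purpose in \cite{OAI1}, there to construct monoids and algebras.

\subsection{Open questions}\label{ssec:open}

Theorem~\ref{thrm:main} preserves finiteness properties, but above dimension two it does not improve them. One can first apply \cite{OAI2} to make $H$ of type $\F_\infty$, but this introduces torsion.

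\begin{question}
Does every finitely generated torsion-free group with solvable word problem embed in a torsion-free simple group of type $\F_\infty$?
\end{question}

We were also unable to lower the number five in Theorem~\ref{thrm:main}(iv) to one. Osin \cite{Osin} constructed infinite finitely generated groups with two conjugacy classes, and the existence of a finitely presented example is among the problems listed in \cite{Sapir}.

\begin{question}
Does every torsion-free hyperbolic group embed in a finitely presented group with two conjugacy classes?
\end{question}

\medskip

Section~\ref{sec:tools} contains two general lemmas. In Section~\ref{sec:higman} we construct the embedding $Q\le\Pi$ for a general group $Q$, and in Section~\ref{sec:sc} we define and study the particular group $Q$ that we need. In Section~\ref{sec:ending} we construct $G$ and prove the results stated above.

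\section{Graphs of spaces}\label{sec:tools}

In this section we record one algebraic and one topological lemma, each of which will be used several times.

\subsection{Subgroups of HNN extensions}

Let $V^*$ be an HNN extension of a group $V$ with finitely many stable letters. If $r$ is a stable letter or its inverse, write $E_r$ for the associated subgroup, so that $rE_rr^{-1}=E_{r^{-1}}$.

\begin{lemma}\label{lem:hnn}
Let $U\le V$, and let $I$ be a set of stable letters such that $r(U\cap E_r)r^{-1}=U\cap E_{r^{-1}}$ for all $r\in I$. Put $U^*=\langle U,I\rangle$.
\begin{enumerate}
\item $U^*$ is the HNN extension of $U$ along these intersections, its reduced words remain reduced in $V^*$, and $U^*\cap V=U$.
\item Suppose that the subgroups and isomorphisms are given computably, that $V$ has solvable word problem, and that membership is decidable in $U$, in each $E_r$, and in the sets $E_rU$ for $r\in I^{\pm1}$. Then we can decide whether a given $g\in V^*$ lies in $VU^*$, and if so find $v\in V$ with $gU^*=vU^*$. In particular, membership in $U^*$ is decidable.
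\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is immediate from Britton's lemma. For (ii), put $g$ in reduced form. If it contains a stable letter, write it as $g'rv$ with $v\in V$. If $g\in VU^*$, then Britton's lemma shows that $r\in I^{\pm1}$ and $v\in E_rU$. When these conditions hold, find $e\in E_r$ with $v\in eU$. Then $gU^*=g'(rer^{-1})U^*$, and the new representative has fewer stable letters. We finish by induction.
\end{proof}

\subsection{Cutting planar surfaces}

We use graphs of spaces as in \cite{SW}. Vertex and edge spaces are aspherical and attaching maps are $\pi_1$-injective, so the total space is aspherical and the vertex spaces are $\pi_1$-injective. The middle of an edge cylinder is a \newword{wall}, and our paths cross walls only over base points. A \newword{backtrack} is a subpath that leaves a wall, returns to the same side of it without meeting a wall in between, and is homotopic into that wall relative to its endpoints. A path with no backtrack is \newword{reduced}.

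\begin{definition}[Surface]
A \newword{surface} is a compact subsurface $\Sigma$ of the $2$-sphere, not necessarily connected, together with finitely many points of $\partial\Sigma$ called \newword{corners}, at least one on each boundary circle. The corners divide $\partial\Sigma$ into \newword{sides}.
\end{definition}

\begin{lemma}[Cutting]\label{lem:cut}
Let $\Sigma\ne S^2$ be a surface with $d$ sides, and let $f$ be a map from $\Sigma$ to a graph of spaces that sends corners into vertex spaces and sides to reduced paths. After a homotopy relative to $\partial\Sigma$, the preimage of the walls consists of finitely many disjoint arcs and circles, and none of the circles bounds a disk in $\Sigma$. Cut $\Sigma$ along these into \newword{regions}, and let $a(\Omega)$ be the number of cutting arcs in the boundary of a region $\Omega$.
\begin{enumerate}
\item The regions that contain a corner have at most $13d$ sides in total, after adding a corner at each end of each arc and one on each circle.
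\item Call a disk region with no corner and $a(\Omega)=2$ a \newword{rectangle}. The sum of $a(\Omega)$ over the other regions with no corner is at most $12d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Make $f$ transverse to the walls. An innermost circle bounding a disk maps to a loop that is trivial in a vertex space, hence in the wall, so it can be removed by a homotopy.

Put $\ind(\Omega)=\chi(\Omega)-a(\Omega)/2$. The indices add up to $\chi(\Sigma)$, which is at least $-d$. A region of positive index is a disk with $a(\Omega)\le1$. Such a region contains a corner, since otherwise it would be bounded by a cutting circle or would exhibit a backtrack in a side.

At most $d$ regions contain a corner. If $b(\Omega)$ is the number of boundary circles of $\Omega$, then $\chi(\Omega)=2-b(\Omega)$, so summing over these regions gives $\sum\bigl(b(\Omega)+a(\Omega)/2\bigr)\le 3d$. They have at most $d+\sum\bigl(2a(\Omega)+b(\Omega)\bigr)\le 13d$ corners after cutting, which proves (i). Their indices add up to at most $d$, so the indices of the remaining regions add up to at least $-2d$. Each of the remaining regions that is not a rectangle has $a(\Omega)\le 6\,|\ind(\Omega)|$, which proves (ii).
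\end{proof}

\section{An aspherical Higman embedding}\label{sec:higman}

Throughout this section $X=\{x_1,x_2\}$, and
\[
Q=\langle X\mid \rho_1,\rho_2,\ldots\rangle
\]
is a computably enumerable presentation in which $x_1$ and $x_2$ have infinite order. Inserting cancelling letters, we assume that each relator has length at least~$3$. The \newword{rose} is the graph with one vertex $*$ and loops $x_1,x_2$, and $K$ is a classifying space for $Q$ that contains the rose.

We will enlarge $K$ to an aspherical complex $Y$ with finitely presented fundamental group. Subsection~\ref{ssec:gadget} provides the part of $Y$ that does the computing, and Subsections~\ref{ssec:hemi} and~\ref{ssec:Y} construct $Y$. Subsections~\ref{ssec:taut} and~\ref{ssec:extract} study paths and surfaces in $Y$.

\subsection{Encoding a computable gluing}\label{ssec:gadget}

Let $\Phi$ be a finite set, and let $\nu$ be a partial function from $\Phi\times\N$ to $\N$ that is primitive recursive on a primitive recursive domain and has decidable image. For $\varphi\in\Phi$ let $F_\varphi$ be the free group on $s_\varphi,t_\varphi$, and write $t_{\varphi,c}=s_\varphi^c t_\varphi s_\varphi^{-c}$. Let $F$ be the free product of the $F_\varphi$. Define $A(\nu)$ by adjoining to $F$ a generator $a_\varphi$ for each $\varphi\in\Phi$, with relations
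\[
t_{\varphi,2^m}\,a_\varphi\,t_{\varphi,2^m}^{-1}=t_{\psi,2^n}\,a_\psi\,t_{\psi,2^n}^{-1}
\qquad\text{whenever }\nu(\varphi,m)=\nu(\psi,n).
\]

\begin{proposition}\label{prop:gadget}
The group $A(\nu)$ embeds in a group $W$ that has a finite aspherical presentation and solvable word problem, and membership in $A(\nu)$ is decidable in $W$. The presentation, the embedding and the algorithms are obtained effectively from a primitive recursive definition of $\nu$ and an algorithm for its image.
\end{proposition}

\begin{proof}
\emph{A machine.} A primitive recursive function is computed by a program all of whose loops are bounded \cite{MR}. If each loop is given its own counter, such a program becomes a deterministic counter machine that halts from every configuration. We use a machine of this kind whose states include the elements of $\Phi$ and a terminal state $\fin$. Started in state $\varphi$ with $n$ in its first counter, it checks that the other counters are zero and that $\nu(\varphi,n)$ is defined, and otherwise stops in a rejecting state. It then emits $\nu(\varphi,n)$ ticks, clears all counters, and enters the state $\fin$.

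Record the counters as the exponents in an integer $c=2^{n_1}3^{n_2}\cdots$. A \newword{configuration} is now a pair $(i,c)$ with $i$ a state and $c\in\Z$. The machine consists of finitely many instructions with disjoint domains, each of the form
\[
r\colon (i,\,b+pk)\longmapsto (j,\,b'+p'k)\qquad(k\in\Z),
\]
where $p,p'\ge1$, and each emitting $\varepsilon\in\{0,1\}$ ticks. Call a configuration $\kappa$ \newword{accepting} if its run ends at $(\fin,1)$, and let $\mu(\kappa)$ be the number of ticks emitted in that run. Runs with $c\ge1$ halt, and runs with $c\le0$ keep $c\le 0$, so acceptance is decidable. A configuration $(\varphi,c)$ with $\varphi\in\Phi$ is accepting if and only if $c=2^n$ with $\nu(\varphi,n)$ defined, and then $\mu(\varphi,c)=\nu(\varphi,n)$.

\emph{The group $W$.} Let $N$ be the free group on letters $s_0,t_0$ together with letters $q_i,s_i,t_i$ for each state $i$. Thus $F$ is a free factor of $N$. Put $t_{i,c}=s_i^ct_is_i^{-c}$, also for $i=0$, and let $N_0\le N$ be the subgroup freely generated by all the $q_i$ and $t_{i,c}$.

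Let $\Gamma$ be the graph with vertices $o$, $\omega_i$ and $v_n$ $(n\in\Z)$, with an edge $q_i$ from $o$ to $\omega_i$, an edge $t_{0,n}$ from $o$ to $v_n$, and an edge $t_{i,c}$ from $\omega_i$ to $v_{\mu(i,c)}$ for each accepting $(i,c)$. Reading words from right to left, its fundamental group at $o$ is the subgroup $\Delta\le N_0$ freely generated by the elements
\[
g_\kappa=t_{0,\mu(\kappa)}^{-1}\,t_{i,c}\,q_i\qquad(\kappa=(i,c)\text{ accepting}).
\]
No letter labels two edges, so the Schreier graph of $N_0/\Delta$ is obtained from $\Gamma$ by attaching trees. In particular, the intersection of $\Delta$ with the subgroup generated by any set of basis letters of $N_0$ is carried by the edges of $\Gamma$ with those labels.

Let $M$ be the HNN extension of $N$ with one stable letter $r$ for each instruction, conjugating
\[
(q_i,\ s_i^p,\ t_{i,b},\ s_0,\ t_{0,\varepsilon})\quad\text{to}\quad(q_j,\ s_j^{p'},\ t_{j,b'},\ s_0,\ t_{0,0}).
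\]
Both tuples are free bases of the subgroups $E_r$ and $E_{r^{-1}}$ that they generate. The group $E_r\cap N_0$ is generated by $q_i$, the $t_{i,b+pk}$ and the $t_{0,n}$. Hence $E_r\cap\Delta$ is freely generated by the $g_\kappa$ with $\kappa$ in the domain of $r$, and likewise $E_{r^{-1}}\cap\Delta$ by those with $\kappa$ in the range. By determinism, $\kappa$ is accepting if and only if $r(\kappa)$ is, and then $rg_\kappa r^{-1}=g_{r(\kappa)}$.

Let $L$ be generated by $\Delta$ and the letters $r$. By Lemma~\ref{lem:hnn}, we have $L\cap N=\Delta$, and $L$ is presented by the relations $rg_\kappa r^{-1}=g_{r(\kappa)}$. These relations eliminate every $g_\kappa$ except $g_{(\fin,1)}$, so $L$ is free on this element and the letters $r$. Set
\[
W=\langle M,a\mid [a,L]=1\rangle .
\]
This group is obtained from a free group of finite rank by HNN extensions along free subgroups of finite rank, so it has a finite aspherical presentation. It is the semidirect product of $M$ with the free group on the set $M/L$, and $N/\Delta\subseteq M/L$.

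\emph{The embedding.} In the same way, $A(\nu)$ is the semidirect product of $F$ with the free group on the $F$-set $\Theta$ generated by points $\omega_\varphi$ subject to $t_{\varphi,2^m}\omega_\varphi=t_{\psi,2^n}\omega_\psi$ whenever $\nu(\varphi,m)=\nu(\psi,n)$. These relations hold for the points $\omega_\varphi=q_\varphi\Delta$ of $N/\Delta$. Conversely, suppose that $f\in F$ takes $\omega_\varphi$ to $\omega_\psi$ in $N/\Delta$. Then $f\in F\cap N_0$, and its reduced form labels a path in $\Gamma$ that uses only edges $t_{i,c}$ with $i\in\Phi$. So $f\omega_\varphi=\omega_\psi$ already in $\Theta$. Thus $\Theta$ injects into $M/L$, and $a_\varphi\mapsto q_\varphi aq_\varphi^{-1}$ embeds $A(\nu)$ in $W$.

\emph{The algorithms.} Given $g\in N$, we claim that we can decide whether $g\Delta\in E_r\cdot o$, and whether $g\Delta\in\Theta=F\cdot\{\omega_\varphi\}$. Let $S$ denote $E_r$ or $F$; the case of $E_{r^{-1}}$ is the same. A necessary condition is that $g\in SN_0$. Both $S$ and $N_0$ are free products of subgroups of the factors $\langle q_i\rangle$ and $\langle s_i,t_i\rangle$, and $N_0$ meets $\langle s_i,t_i\rangle$ in the kernel of the exponent sum of $s_i$. So the free product normal form decides this condition, and after multiplying by an element of $S$ we may assume that $g\in N_0$. Now only $S\cap N_0$ matters, and this is generated by a decidable set of basis letters. The point $g\Delta$ is reached from a vertex of $\Gamma$ by a computable path in an attached tree. We check whether this path uses only letters of $S$, and whether the vertex lies in the relevant component of the subgraph of $\Gamma$ labelled by such letters. For $S=E_r$ the relevant vertices are $o$, $\omega_i$ and all $v_n$. For $S=F$ they are the $\omega_\varphi$ and the $v_n$ with $n$ in the image of $\nu$. This proves the claim.

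By Lemma~\ref{lem:hnn}(ii) we can now decide membership in $L$, and whether a point of $M/L$ lies in $\Theta$. This solves the word problem in $W$. An element of $W$ lies in $A(\nu)$ exactly when its $M$-coordinate lies in $F$ and its other coordinate is a reduced word in $\Theta$, so this is decidable too.
\end{proof}

\subsection{Hemispheres}\label{ssec:hemi}

For a relator $\rho$ of length $n$, take a cylinder tiled by squares, of circumference $n$ and height $n$, and close its top with an $n$-gon triangulated in a zigzag. Attach the resulting disk to the rose along $\rho$, and call it the \newword{hemisphere} of $\rho$. An edge path in the disk with both ends on the boundary is homotopic to a boundary path of no greater length. Indeed, either it projects vertically to the boundary, or it has length at least $2n$.

The vertex degrees in these disks are bounded. So with a fixed finite set of colors we can greedily color the interior edges, in such a way that distinct edges lying in faces with a common vertex get different colors. We reserve special colors for the edges that meet the boundary and orient those edges away from it. Orient the other edges by any fixed rule. The \newword{type} of a face is the word in the colors and $X$ read around it from a chosen vertex.

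Let $\Phi$ be the finite set of all possible types. These are the words in three or four distinct ordinary colors, with signs, and the words $x_i^{\pm1}e_1e_2^{\pm1}e_3^{-1}$ with $e_1\ne e_3$ special and $e_2$ ordinary. Name each edge and face by a natural number that encodes the computation enumerating its relator, together with its position in the disk. Then the sets of names, the colors, the types and the incidences are primitive recursive, uniformly in the enumeration of the relators.

Denote the face with name $n$ and type $\varphi$ by $(\varphi,t_{\varphi,2^n})$. For every other $m\in F_\varphi$, add a \newword{dummy face} $(\varphi,m)$ of type $\varphi$ with new colored edges. It is attached to the rose along its $X$-edge if it has one, and is otherwise a separate component. Let $D$ be the resulting complex. Its component $D_*$ containing the rose deformation retracts to the presentation complex of $Q$.

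Let $B_\varphi$ be the union of $*$ and the faces of type $\varphi$, and let $B_e$ be the union of $*$ and the edges of color $e$. The coloring rule gives the following.
\begin{enumerate}[label=(D\arabic*)]
\item The faces of $B_\varphi$ meet only in the rose. So its components are contractible, unless $B_\varphi$ is a \newword{book} of squares attached along a loop $x_i$. The group $F_\varphi$ acts on $B_\varphi$ by $m\cdot(\varphi,m')=(\varphi,mm')$, fixing its intersection with the rose.
\item $B_e$ is a forest whose edges meet only at $*$.
\item If $e$ occurs in $\varphi$, then an edge of color $e$ that has an endpoint in $B_\varphi\setminus\{*\}$ lies in $B_\varphi$.
\end{enumerate}
Call a path in $D$ \newword{short} if it consists of at most two edges and one power of some $x_i$. Every edge path in $B_\varphi$ or $B_e$ is homotopic there to a short one.

\subsection{The complex \texorpdfstring{$Y$}{Y}}\label{ssec:Y}

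We construct $Y_0\subset Y_1\subset Y_2\subset Y_3=Y$. Each inclusion exhibits the components of the smaller complex as vertex spaces in a graph of spaces. We refer to the walls added in $Y_j$ as having \newword{level} $j$, and we write $\Pi_j=\pi_1(Y_j)$ for $j\ge1$ and $\Pi=\Pi_3$.

\emph{Level $0$.} Extend the identity of the rose to a map $D_*\to K$, and attach its mapping cylinder, relative to the rose, to $D$. One component of the result $Y_0$ deformation retracts to $K$, and the others are contractible.

\emph{Level $1$.} Join $*$ to each other vertex of $D$ by a new edge, called a \newword{port}. For a subcomplex $B\subseteq D$ containing $*$, let $B^+$ be the union of $B$ with the ports of its vertices. Since the $x_i$ have infinite order, the components of $B_\varphi$ and $B_e$ are $\pi_1$-injective in $Y_0$. So reduced paths in $B_\varphi^+$ and $B_e^+$ are reduced in $Y_1$, and the free groups
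\[
U_\varphi=\pi_1(B_\varphi^+)\qquad\text{and}\qquad U_e=\pi_1(B_e^+)
\]
are subgroups of $\Pi_1$. The group $U_e$ has one free generator for each edge of color $e$. Suppose that $e$ occurs in $\varphi$. A reduced loop in $B_e^+$ that represents an element of $U_\varphi$ crosses only ports of vertices of $B_\varphi$. So by (D3), $U_e\cap U_\varphi$ is generated by the edges of color $e$ in $B_\varphi$.

\emph{Level $2$.} For each $\varphi$ and each $\sigma\in\{s_\varphi,t_\varphi\}$, attach a cylinder $B_\varphi^+\times[0,1]$ to $Y_1$, by the inclusion at one end and the automorphism $\sigma$ at the other. Thus $\Pi_2$ is an HNN extension of $\Pi_1$ in which $F_\varphi$ normalizes $U_\varphi$.

Let $Z_e\subset Y_2$ be the union of $B_e^+$ with the parts of these cylinders lying over $B_e^+\cap B_\varphi^+$, for the types $\varphi$ in which $e$ occurs. It is a graph of graphs, hence aspherical. By Lemma~\ref{lem:hnn}(i), its reduced paths are reduced in $Y_2$, and $A_e=\pi_1(Z_e)$ is a subgroup of $\Pi_2$. Let $a_\varphi$ be the generator of $U_e$ belonging to the face $(\varphi,1)$. The generator belonging to $(\varphi,m)$ is then $ma_\varphi m^{-1}$, and the only relations are those recording that two faces share an edge. Hence $A_e=A(\nu_e)$, where $\nu_e(\varphi,n)$ is the name of the edge of color $e$ in the face with name $n$ and type $\varphi$.

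\emph{Level $3$.} Embed $A_e$ in a group $W_e$ by Proposition~\ref{prop:gadget}. Attach the presentation complex of $W_e$ to $Y_2$ by a cylinder $Z_e\times[0,1]$ that realizes this embedding.

\begin{proposition}\label{prop:Y}
The complex $Y$ is aspherical, $Q$ embeds in $\Pi$, and the cells of $Y$ outside $K$ have dimension at most $3$. The group $\Pi$ is generated by $X$ and the groups $W_e$, and a finite presentation for it can be computed from the enumeration of the relators of $Q$.

Suppose that the presentation complex of $Q$ becomes aspherical after attaching $c_n$ cells of dimension $n$ for each $n\ge3$. Then $Y$ is homotopy equivalent to a finite $2$-complex with $c_n$ cells of dimension $n$ attached for each $n\ge 3$.
\end{proposition}

\begin{proof}
The first sentence holds by construction. The complex $Y_0$ is homotopy equivalent, relative to $D$, to $D$ with the given higher cells attached. It therefore suffices to carry out the construction with $D$ in place of $Y_0$, and to show that the result is homotopy equivalent to an explicit finite $2$-complex.

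Collapse the tree formed by the ports, so that $Y_2$ has a single vertex. Its $3$-cells join the face $(\varphi,m)$ to the face $(\varphi,\sigma m)$, so for each $\varphi$ they correspond to the edges of the Cayley tree of $F_\varphi$. Cancel them against the faces $(\varphi,m)$ with $m\ne1$, along this tree. This is a deformation retraction onto the union of the $Z_e$ with a finite $2$-complex $Y'$. Here $Y'$ consists of the rose, the faces $(\varphi,1)$, the loops $s_\varphi$ and $t_\varphi$, and, for each book, two tori expressing that these loops commute with its spine.

Each $Z_e$ meets the rest of this union in a finite graph $R_e\subset Y'$. Attaching $Z_e$ along $R_e$, and then the complex of $W_e$ along $Z_e$, gives the same homotopy type as attaching the complex of $W_e$ directly along $R_e$. The result is a finite $2$-complex, computable from the functions $\nu_e$. Every loop in its $1$-skeleton other than $x_1,x_2$ represents an element of some $W_e$.
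\end{proof}

\subsection{Taut paths}\label{ssec:taut}

We consider edge paths in $Y$ whose maximal subpaths in $Y_0$, called their \newword{pieces}, lie in $D$.

\begin{definition}[Taut, short]
Such a path is \newword{taut} if it is reduced at level $3$, its maximal subpaths in $Y_2$ are reduced at level $2$, and its maximal subpaths in $Y_1$ are reduced at level $1$. A taut path is \newword{short} if all its pieces are short.
\end{definition}

By the previous subsection, every loop in $B_\varphi^+$ or $Z_e$ is homotopic within that space to a short taut loop. Every element of $W_e$ is also represented by a short taut loop: either it lies in $A_e$, or it is represented by a reduced loop that crosses one wall and returns.

\begin{lemma}\label{lem:taut}
Given algorithms for the word problem in $Q$ and for membership in $\langle x_1\rangle$ and $\langle x_2\rangle$, we can solve the word problem in $\Pi$ and compute a taut loop representing any given element.
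\end{lemma}

\begin{proof}
We can decide whether two paths in $D$ are homotopic, so we can compute reduced paths in $Y_1$. We can also decide whether a path in $D$ is homotopic into $B_e$ or $B_\varphi$. There is at most one candidate homotopy class, except in a book, where the question is one of membership in $\langle x_i\rangle$. Applying this to the pieces of a reduced loop decides membership in $U_e$ and $U_\varphi$.

Next let $e$ occur in $\varphi$, and suppose that $g\in U_\varphi U_e$. Write $g=\alpha\beta$ with $\beta\in U_e$ of least length. If $\beta\ne1$, its first letter is an edge outside $B_\varphi$, so by (D3) the first port that it crosses does not belong to $B_\varphi^+$. Hence no port crossing of $\beta$ cancels in the product. Every letter of $\beta$ accounts for a port crossing at one of its endpoints. So the reduced loop for $g$ leaves only finitely many candidates for $\beta$, and membership in $U_\varphi U_e$ is decidable.

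Lemma~\ref{lem:hnn}(ii) now decides membership in $A_e\le\Pi_2$, and Proposition~\ref{prop:gadget} decides membership in $A_e\le W_e$. So we can detect and remove backtracks at level $3$, then at level $2$, and then at level $1$. A taut loop is trivial only if it crosses no wall and is trivial in $Q$.
\end{proof}

\subsection{Surfaces in \texorpdfstring{$Y$}{Y}}\label{ssec:extract}

The constant in the next proposition does not depend on $Q$. This is what will allow $Q$ to depend on $\Pi$.

\begin{proposition}[Extraction]\label{prop:extract}
Let $\Sigma\ne S^2$ be a surface with $d$ sides, and let $f\colon\Sigma\to Y$ map each side to a taut loop at $*$. Suppose that each side is designated as \newword{flat}, in which case it must lie in the rose, or as short, in which case it must be short, or as \newword{long}. Let $\lambda$ be the total length of the long sides.

After a homotopy of $f$ relative to $\partial\Sigma$, there are a surface $\Sigma_0\subseteq\Sigma$ with at most $10^4d$ sides and a map $f_0\colon\Sigma_0\to K$ with the following properties.
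\begin{enumerate}
\item Every flat side of $\Sigma$ is a side of $\Sigma_0$. Each other side of $\Sigma_0$ is either mapped by $f_0$ to a power of some $x_i$, or is \newword{exposed} and mapped to a word in $X$.
\item The map $f_0$ is homotopic to $f|_{\Sigma_0}$ in $Y$, relative to the flat sides and the endpoints of the exposed sides.
\item Exposed sides occur only if there is a long side, and their total length is at most $\lambda+10^4d$. The initial point of each is joined to a long side by an arc of $\partial\Sigma_0$ that $f$ maps to a path in $D$, of length at most $10^4d$, meeting $*$ only at that initial point.
\item If $\Sigma$ is an annulus with two sides, both flat, then each component of $\Sigma_0$ is an annulus.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:cut} at level $3$, and keep the regions that contain a corner. They form a surface with at most $13d$ sides that maps to $Y_2$. Each side is either part of an old side or a loop in some $Z_e$, and we homotope the latter within the wall to a short taut loop. All sides are now reduced at level $2$, so we can repeat this at level $2$, where the new sides lie in the spaces $B_\varphi^+$. We repeat it once more at level $1$, where the new sides are constant.

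Flat sides cross no walls, so they survive. Let $\Sigma_0$ be the union of the final regions that contain a flat side. It maps to the component of $Y_0$ containing $K$. It has at most $13^3d$ sides, each of which is a flat side, a piece of a long side, or a short path in $D$. If $\Sigma$ is as in (iv), then at each level the region containing a given flat side is an annulus, because no cutting circle bounds a disk and no cutting arc ends on a flat side.

It remains to move $\partial\Sigma_0$ into the rose. A boundary circle that avoids $*$ lies in one hemisphere or dummy face, and we homotope it to the constant loop at $*$. Any other boundary circle consists of edges of the rose and of excursions from $*$ to $*$, each of which lies in one hemisphere or dummy face. We homotope each excursion to a word in $X$ of no greater length.

To define the exposed sides, extend each piece of a long side on these circles, in both directions, to the nearest visit to $*$, and merge arcs that overlap. The short paths contain at most $2\cdot13^3d$ edges outside the rose altogether, which gives (iii). Make each remaining letter produced by an excursion into a side, and likewise each power of $x_i$ in a short path. This gives at most $3\cdot13^3d\le10^4d$ sides. Finally, compose with the retraction to $K$.
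\end{proof}

\section{Small cancellation with five conjugates}\label{sec:sc}

Fix $H$ and $K_H$ as in Theorem~\ref{thrm:main}. In this section we associate a group $Q$ to each Turing machine $\T$, and prove an inequality for surfaces in its classifying space.

\subsection{The group \texorpdfstring{$Q$}{Q}}

Let $P=\langle x_1\rangle*\langle x_2\rangle*H$, with classifying space $K_P$ the wedge of the rose and $K_H$. A \newword{syllable} is a nontrivial element of one of the three factors. A nonempty reduced word $w$ in $X$ is \newword{approved} if $\T$ halts on input $w$ with output $1$, and then $\tau(w)$ denotes the running time.

A \newword{label} is a generator $h$ of $H$, a positive integer $j$, or a triple $(w,g,i)$ where $w$ is approved, $g$ is a reduced word in $X$, and $1\le i\le5$. Put
\[
\ell(h)=\ell(j)=10^7,\qquad \ell(w,g,i)=10^7\bigl(1+|w|+|g|+\tau(w)\bigr).
\]
Fix a computable injection $(\alpha,p)\mapsto n(\alpha,p)$ into the positive integers. The \newword{code word} with label $\alpha$ is the alternating word
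\[
y_\alpha=x_1^{n(\alpha,1)}x_2^{n(\alpha,2)}x_1^{n(\alpha,3)}\cdots
\]
with $\ell(\alpha)$ syllables. Thus a syllable of a code word determines both the label and its own position in the word.

Let $Q$ be the quotient of $P$ by the relators
\[
h^{-1}y_h\qquad\text{and}\qquad r_{w,g}=g^{-1}\prod_{i=1}^5 y_{(w,g,i)}\,w\,y_{(w,g,i)}^{-1},
\]
and let $K_Q$ be obtained from $K_P$ by attaching the corresponding $2$-cells. The \newword{weight} of a relator is the value of $\ell$ on its code words. There are only finitely many relators below any given weight, and we can list them by running $\T$ for a bounded time. The words $y_j$ are reserved for Section~\ref{sec:ending}.

\subsection{Pictures}

A \newword{picture} is a map $f\colon\Sigma\to K_Q$ from a surface, together with finitely many disjoint disks in the interior of $\Sigma$, called \newword{cells}. Each cell is mapped to the $2$-cell of one of the relators above by its characteristic map, and the complement $\Sigma^\circ$ of their interiors is mapped to $K_P$. Each side of $\Sigma$ is mapped to a reduced word in $P$, and is designated as one of the following:
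\begin{itemize}
\item a \newword{link}, whose word is some $y_j^{\pm1}$;
\item \newword{plain}, whose word has at most one syllable;
\item \newword{exposed}, whose word is arbitrary.
\end{itemize}
Links have weight $10^7$, and $\|f\|$ denotes the total weight of the cells and links.

Two cells, or two links, \newword{cancel} if they carry the same word with opposite orientations, and corresponding points of them are joined by an arc in $\Sigma^\circ$ whose image is null-homotopic in $K_P$. A picture is \newword{reduced} if nothing cancels. Since $K_P$ is aspherical, a cancelling pair of cells can be removed by a homotopy relative to $\partial\Sigma$.

A circle in $\Sigma^\circ$ is \newword{bad} if its image is freely homotopic in $K_P$ to $w^{\pm1}$ for some approved $w$. A picture is \newword{admissible} if it is reduced and there do not exist five bad circles bounding pairwise disjoint disks in $S^2$.

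\begin{lemma}[The counting lemma]\label{lem:count}
Let $f$ be an admissible picture with $d$ sides, whose exposed sides have $m$ syllables in total. Then
\[
\|f\|\le 65d+5m.
\]
If $\|f\|>65d$, then some arc in $\Sigma^\circ$ with null-homotopic image joins an endpoint of a syllable of an exposed side to an endpoint of a syllable of a cell or link.
\end{lemma}

\begin{proof}
We may assume that $\|f\|>0$. Divide the boundary of each cell into sides by making each code word a side and each remaining letter a plain side, omitting any generator of $H$ that is trivial. A cell of weight $\ell$ gets at most $\ell/100$ sides, so $\Sigma^\circ$ has $d^\circ\le d+\|f\|/100$ sides.

Regard $K_P$ as a graph of spaces in which a central point is joined by an edge to each of the three factors, and apply Lemma~\ref{lem:cut} to $\Sigma^\circ$. The corners map to the central point. Each syllable lies in a region $\Omega$ that maps to a factor, and such a region has no corner and contains exactly $a(\Omega)$ syllables. So all but at most $12d^\circ$ syllables lie in rectangles. A rectangle pairs two mutually inverse syllables.

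Call a syllable of a code word on a cell or link \newword{free} if it is not paired with another such syllable. Let $m'\le m$ be the number that are paired with syllables of exposed sides. There are at most $d^\circ$ plain sides, so there are at most $13d^\circ+m'$ free syllables. We claim that there are at least $\|f\|/3$ of them. Given this, $(\frac13-\frac{13}{100})\|f\|\le13d+m'$, so $\|f\|\le65d+5m'$, and both statements follow.

Two paired code syllables have the same label and position. Since $f$ is reduced, every code syllable on a link or on a cell $h^{-1}y_h$ is free. For the same reason, a pairing between code syllables on cells $r_{w,g}$ must join an occurrence of $y_{(w,g,i)}$ to an occurrence of $y_{(w,g,i)}^{-1}$, on cells of the same orientation.

Fix the relator $r_{w,g}$ and a position $p$. Each cell for this relator has ten syllables in position $p$, which we call \emph{slots}. Let $S$ be a component of the union of these cells with the rectangles that pair two slots. Suppose that $S$ has $n$ cells, $u$ free slots, and $b$ boundary circles. It has $(10n-u)/2$ rectangles and is planar, so
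\begin{equation}\label{eq:euler}
n-\frac{10n-u}{2}=2-b.
\end{equation}
The slots cut the boundary of each cell into ten gaps. Five are \emph{inner} gaps, lying between $y_{(w,g,i)}$ and $y_{(w,g,i)}^{-1}$ and labelled by conjugates of $w$. The other five are \emph{outer} gaps.

Follow a boundary circle of $S$ that contains no free slot. After crossing a rectangle, the $i$th inner gap is followed by another $i$th inner gap, while the $i$th outer gap is followed by an $(i+1)$st outer gap, with indices modulo~$5$. So the circle consists either of inner gaps, or of a multiple of five outer gaps. A circle with just one inner gap is bad. The boundary circles of $S$ bound disjoint disks in $S^2$, so at most four are bad. Therefore
\[
b\le u+n+\frac{5n+4}{2}.
\]
Together with \eqref{eq:euler} this gives $u\ge n/3$. Summing over components, positions and relators proves the claim.
\end{proof}

Suppose that the arc provided by Lemma~\ref{lem:count} ends on a cell. We can then \newword{push} the exposed side across that cell, by cutting along the arc and deleting the cell. This inserts a cyclic conjugate of a relator or its inverse between two syllables of the exposed word, and we reduce the new word by a homotopy in $K_P$. The result is an admissible picture with the same number of sides and one cell fewer.

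\subsection{Cautious machines}

Let $u\in P$ have $m$ syllables. Define $\Search(u)\subseteq P$ to be the set of elements obtainable from $u$ by at most $130+5m$ successive insertions as above, using relators of weight at most $130+5m$ and reducing after each insertion. This set is finite and can be computed from $\T$ and $u$, because $H$ has solvable word problem. All its elements equal $u$ in $Q$.

\begin{definition}[Cautious]
The machine $\T$ is \newword{cautious} if $1\notin\Search(w)$ for every approved word $w$.
\end{definition}

\begin{proposition}\label{prop:Q}
Suppose that $\T$ is cautious.
\begin{enumerate}
\item Every approved word is nontrivial in $Q$.
\item The groups $\langle x_1\rangle$, $\langle x_2\rangle$ and $H$ embed in $Q$, and $K_Q$ is aspherical.
\item An element $u\in P$ equals $x_i^k$ in $Q$ if and only if $x_i^k\in\Search(u)$. In particular, the word problem in $Q$ and membership in $\langle x_i\rangle$ are decidable, uniformly in $\T$.
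\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that (i) fails. Among all pictures on a disk whose boundary is a single exposed side labelled by an approved word $w$, choose one with the fewest cells. It is reduced and has at least one cell. Given five bad circles bounding disjoint disks in $S^2$, at most one of these disks contains $S^2\setminus\Sigma$ and at most one contains all the cells. Any other would give a picture of the same kind with fewer cells. So the picture is admissible.

By Lemma~\ref{lem:count}, its weight is at most $65+5m$, where $m$ is the number of syllables of $w$. While any cell remains the weight exceeds $65$, so we can push across a cell. When none remain, the boundary word is trivial in $P$. Thus $1\in\Search(w)$, a contradiction.

By (i), every reduced picture on a disk or sphere is admissible. Part (iii) follows by the same pushing argument, applied to a disk with an exposed side $u$ and a plain side $x_i^{-k}$.

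A reduced picture on a sphere, or on a disk with one plain side, has weight at most $65$ and so has no cells. Hence the factors of $P$ embed and $\pi_2(K_Q)=0$. The universal cover of $K_Q$ is obtained from disjoint copies of the universal cover of $K_H$ by attaching cells of dimension at most $2$. Its homology therefore vanishes above degree $2$ as well, and so it is contractible.
\end{proof}

\section{Boone--Higman embeddings}\label{sec:ending}

We now combine the two constructions. Collapsing each edge $h$ of $K_Q$ across the cell $h^{-1}y_h$ gives a homotopy equivalent complex. It consists of the complex of a computably enumerable presentation of $Q$ on $X$, together with the cells of $K_H$ of dimension at least $3$.

Suppose that $\T$ is cautious. By Proposition~\ref{prop:Q}, Section~\ref{sec:higman} applies to this presentation with $K=K_Q$, and gives a complex $Y$ with fundamental group $\Pi$. List the generators of all the groups $W_e$ as $z_1,\ldots,z_s$, and represent them by short taut loops. Define
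\[
G=\Pi\big/\bigl\langle\!\bigl\langle\, z_j^{-1}y_j \ (1\le j\le s)\,\bigr\rangle\!\bigr\rangle,
\]
and let $K_G$ be obtained from $Y$ by attaching $2$-cells along these \newword{linking relators}. The group $G$ is finitely presented and is generated by $x_1$ and $x_2$.

\subsection{Diagrams}

The \newword{area} of an element of $\Pi$ is the least number of conjugates of linking relators and their inverses whose product is that element. It is $\infty$ if the element is nontrivial in $G$. Let $k_0$ be the least area of an approved word, or $\infty$ if there is none. By Proposition~\ref{prop:Q}(i), we have $k_0\ge1$.

A \newword{diagram} is a map from a sphere, disk or annulus to $K_G$, transverse to the centers of the new $2$-cells. Removing the $k$ disks that map to these cells leaves a surface $\Sigma$ with $k$ \newword{holes}, and a map $f\colon\Sigma\to Y$. Each hole has one short side $z_j^{\pm1}$ and one flat side $y_j^{\pm1}$. We allow at most two further sides, called \newword{outer} sides. Each outer side is long, short, or flat, and a flat outer side may be designated as representing an element of $H$.

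A diagram is \newword{reduced} if no arc in $\Sigma$ with null-homotopic image in $Y$ joins corresponding points of two holes that carry the same relator with opposite orientations. Since $Y$ is aspherical, such a pair of holes can be removed by a homotopy in $K_G$ relative to the boundary. So every diagram is homotopic to a reduced one.

Given a reduced diagram with $\Sigma\neq S^2$, apply Proposition~\ref{prop:extract} to get $f_0\colon\Sigma_0\to K_Q$. We make this into a picture as follows. The flat sides of the holes become links, and the sides mapping to powers of $x_i$ become plain. A flat outer side designated as an element of $H$ is homotoped into $K_H$ and becomes plain. Any other flat outer side becomes exposed. Finally, we freely reduce the exposed words and remove all cancelling pairs of cells. We call the result the \newword{extracted picture}.

\begin{lemma}\label{lem:diagram}
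Consider a reduced diagram with $k\le k_0$ holes. Its extracted picture $f_0$ is admissible. If $f_0$ has $d_0$ sides, and its exposed sides have $m$ syllables in total, then
\[
130\,d_0<10^7\max(k,1)\qquad\text{and}\qquad 10^7k\le\|f_0\|\le10m.
\]
In particular, if there is no exposed side, then there are no holes and no cells.
\end{lemma}

\begin{proof}
A cancelling pair of links would give a cancelling pair of holes, so $f_0$ is reduced. Suppose that five bad circles bound disjoint disks in $S^2$. At most two of these disks contain an outer boundary circle of the diagram, and if $k\ge1$ then at most one contains all the holes. Any other disk shows that some approved word has area less than $\max(k,1)\le k_0$, which is impossible. So $f_0$ is admissible.

The first inequality follows from $d_0\le10^4(2k+2)$. If $\|f_0\|>0$, then $\|f_0\|\ge10^7\max(k,1)>130d_0$. Lemma~\ref{lem:count} now gives $\|f_0\|\le\frac12\|f_0\|+5m$.
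\end{proof}

This bounds the number of holes. To search for diagrams, we also need to bound the conjugating elements.

\begin{lemma}\label{lem:conjugators}
Given $u\in\Pi$ and $k\ge1$, we can compute, uniformly in the cautious machine $\T$, a finite set $C(u,k)$ of conjugates of linking relators and their inverses with the following property. If $u$ has area $k$ and $k\le k_0$, then $\gamma u$ has area $k-1$ for some $\gamma\in C(u,k)$.
\end{lemma}

\begin{proof}
Compute a taut loop for $u$, using Lemma~\ref{lem:taut} and Proposition~\ref{prop:Q}(iii). Suppose that $u$ has area $k\le k_0$, and take a disk diagram with $k$ holes that has this loop as a long outer side. It is reduced. Proposition~\ref{prop:extract}(iii) gives a computable bound on the length of the exposed words of its extracted picture $f_0$. Lemma~\ref{lem:diagram} then gives a computable bound on $\|f_0\|$.

The links alone have weight greater than $65d_0$. So Lemma~\ref{lem:count} provides an arc from an exposed side to a cell or link, and continues to do so after any number of pushes. Push across cells until the arc ends on a link. The number and the weights of these cells are computably bounded, so the exposed words stay in a computable finite subset of $P$. We obtain an embedded arc in $\Sigma_0$ from the initial point of an exposed side to a link, whose label lies in a computable finite set.

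By Proposition~\ref{prop:extract}(iii), we can extend this backwards to an embedded arc that starts on the outer side of the diagram. The extension is labelled by a path of bounded length in $D$, from a vertex of the loop $u$ to its first visit to $*$. Since $D$ is locally finite away from $*$, these paths also form a computable finite set.

Cut the diagram along the arc and delete the hole at its end. The result has $k-1$ holes. Its boundary represents $\gamma u$, where $\gamma$ is a linking relator or its inverse, conjugated by an initial segment of $u$ followed by the label of the arc and part of the boundary of the hole. Let $C(u,k)$ consist of all the possibilities for $\gamma$.
\end{proof}

\subsection{Choosing the machine}

Consider the following procedure. Its input is an arbitrary Turing machine $\T$ and a nonempty reduced word $w$ in $X$, and it refers to the objects constructed from $\T$.
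\begin{enumerate}[label=(\arabic*)]
\item Compute $\Search(w)$. If it contains $1$, output $0$.
\item Otherwise, for each $0\le k\le|w|$, list all sequences $u_k=w,u_{k-1},\ldots,u_0$ with $u_{j-1}\in C(u_j,j)\,u_j$. If some $u_0$ is trivial in $\Pi$, output $0$.
\item Otherwise, output $1$.
\end{enumerate}
Step (1) halts for every $\T$. The programs used in step (2) can be written down from $\T$ whether or not it is cautious, although we only know that they halt and are correct when it is. So the procedure defines a partial computable function of $(\T,w)$.

By Kleene's recursion theorem \cite[Chapter~11]{Rogers}, there is a machine $\T$ that, on each input $w$, computes the result of the procedure on $(\T,w)$. We fix this machine from now on.

\begin{proposition}\label{prop:fixed}
The machine $\T$ is cautious, and a nonempty reduced word is approved if and only if it is nontrivial in $G$. In particular, $k_0=\infty$.
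\end{proposition}

\begin{proof}
Step (1) ensures that $\T$ is cautious. Hence the programs in step (2) halt and are correct, and $\T$ halts on every nonempty reduced word. An output of $0$ is given only for words that are trivial in $G$, so every nontrivial word is approved.

Suppose that $k_0<\infty$, and let $w$ be an approved word of area $k_0$. Apply Lemma~\ref{lem:diagram} to a disk diagram with $k_0$ holes and flat outer side $w$. This gives $10^7k_0\le10|w|$, so $k_0\le|w|$. Repeated use of Lemma~\ref{lem:conjugators} now gives a sequence as in step (2) in which each $u_j$ has area $j$. Thus $\T$ outputs $0$ on $w$, which is a contradiction.
\end{proof}

\subsection{Proofs of the main results}

Since $k_0=\infty$, Lemma~\ref{lem:diagram} applies to every reduced diagram.

\begin{proof}[Proof of Theorem~\ref{thrm:main}]
\emph{Embeddings.} Suppose that an element of $\Pi$ lies in $H$ or is represented by a short taut loop, and that it is trivial in $G$. The extracted picture of a reduced disk diagram for it has no exposed side. So the diagram has no holes, and the element is trivial in $\Pi$. Hence the groups $H$, $\langle x_1\rangle$, $U_\varphi$ and $W_e$ all embed in $G$. In particular, $G$ is infinite.

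\emph{Simplicity.} Any $g,w\in G$ are represented by reduced words in $X$. If $w\ne1$, then its word is approved by Proposition~\ref{prop:fixed}, and the relator $r_{w,g}$ expresses $g$ as a product of five conjugates of $w$. This proves (iv), and shows that $G$ is simple.

\emph{The classifying space.} A reduced spherical diagram has no holes by Lemma~\ref{lem:diagram}, so it maps to the aspherical complex $Y$. Thus $\pi_2(K_G)=0$.

Let $J$ be the kernel of $\Pi\to G$. The universal cover of $K_G$ is obtained from a classifying space for $J$ by attaching $2$-cells, so its homology in each degree $n\ge3$ is $H_n(J)$. The group $J$ meets every conjugate of $W_e$ and of $U_\varphi$ trivially. Applying Bass--Serre theory at levels $3$, $2$ and $1$, we see that $J$ is a free product of a free group and conjugates of $J\cap Q$. Since $J$ also meets every conjugate of $H$ trivially, the cover of $K_Q$ corresponding to $J\cap Q$ is obtained from disjoint contractible complexes by attaching cells of dimension at most $2$. So $H_n(J)=0$ for $n\ge3$, and $K_G$ is aspherical.

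By Proposition~\ref{prop:Y}, the complex $Y$ is homotopy equivalent to a finite $2$-complex with one further cell for each cell of $K_H$ of dimension at least $3$. We obtain $K_G$ from $Y$ by attaching finitely many $2$-cells, so (i) follows.

\emph{Malnormality.} Suppose that $ghg^{-1}=h'$, with $h,h'\in H$ nontrivial and $g\in G$. Take a reduced annular diagram with outer sides $h$ and $h'$ and a spanning arc representing $g$. By Lemma~\ref{lem:diagram} it has no holes, and its extracted picture maps to $K_P$. By Proposition~\ref{prop:extract}(iv), the component of this picture containing the side $h$ is an annulus. Its other boundary circle cannot be labelled by a word in $X$, since $h$ is not conjugate in $P$ to such a word. So this component is the whole annulus. Then $g$ is the image of an element of $P$ that conjugates $h$ to $h'$, and any such element lies in $H$.

\emph{Distortion.} Suppose that $h\in H\setminus\{1\}$ equals a word $u$ in $X$. Take a reduced disk diagram with flat outer sides $u$ and $h^{-1}$, the latter designated as an element of $H$. By Lemma~\ref{lem:diagram}, its extracted picture has at most $|u|$ cells. Cut the picture as in the proof of Lemma~\ref{lem:count}, and consider the boundary circle of a region that contains the syllable $h^{-1}$. Every other syllable on this circle is a generator of $H$ or its inverse, belonging to a cell, and each cell supplies at most one. The circle lies in a disk diagram, so its label is trivial in $G$, and hence in $H$. Thus $h$ has length at most $|u|$ in the generators of $H$. This completes the proof of (iii).

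\emph{Torsion.} In the universal cover of $K_G$, collapse each copy of the universal cover of $K_H$ to a point. The result is a contractible complex of dimension at most $3$. The group $G$ acts freely on it away from these points, whose stabilizers are the conjugates of $H$. A group of prime order cannot act freely on a finite-dimensional contractible complex, so every element of prime order is conjugate into $H$. A nontrivial element of finite order commutes with one of its powers of prime order, so it too is conjugate into $H$, by malnormality. This proves (ii).
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:classes} and~\ref{cor:dim}]
Part (i) of Corollary~\ref{cor:classes} follows from Theorem~\ref{thrm:main}(ii). For parts (ii) and (iii), apply Theorem~\ref{thrm:main}(i), taking $K_H$ to be a finite classifying space with one vertex, or the given presentation complex, respectively. For Corollary~\ref{cor:dim}, take $K_H$ to be the $n$-torus. Then $G$ has a finite classifying space of dimension $n$ and contains $\Z^n$.
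\end{proof}

\begin{proof}[Proof of Theorem~\ref{thrm:hyp}]
A hyperbolic group has solvable word problem and a classifying space with finitely many cells in each dimension, which can be taken finite if the group is torsion-free \cite[Chapter~III.$\Gamma$]{BrHa}. Collapse a maximal tree in this space and apply Theorem~\ref{thrm:main}.
\end{proof}

\end{document}
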